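\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Ext}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dH}{d_{\mathrm{H}}}
\newcommand{\Kd}{K_{\mathrm{dep}}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title{Dimension-Free Stability Constants for Extremizable Brascamp-Lieb Inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

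\begin{abstract}
We prove that the deficit of an extremizable Brascamp-Lieb inequality controls the squared Hellinger distance to the extremizers, truncated at $1$, with constant $c\lambda/(1+k_0)$. Here $c$ is absolute, $\lambda$ is a spectral gap on symmetric matrices and $k_0$ is the number of independent subspaces. The linear dependence on $\lambda$ is optimal. We deduce sharp dimension-free stability for Young's inequality, with the optimal dependence on the exponents, and for the entropy power inequality, without log-concavity or moment assumptions.
\end{abstract}

\maketitle

\section{Introduction}

Once a sharp inequality is known to be stable, one asks for the size of the stability constant. For the Sobolev inequality, more than thirty years separate the estimate of Bianchi and Egnell \cite{BE} from the constants of optimal order in the dimension found in \cite{DEFFL}. This paper takes up the same question for the Euclidean forward Brascamp-Lieb inequalities.

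\subsection{Brascamp-Lieb inequalities}\label{sec:BL}
Let $C_i:H\to H_i$, $1\le i\le m$, be linear surjections between Euclidean spaces and let $p_i>0$. We denote by $\mathrm{BL}(\mathbf C,p)$ the supremum of $\int_H\prod_i f_i(C_ix)^{p_i}\,dx$ over all probability densities $f_i$ on $H_i$. The datum is \emph{extremizable} if this supremum is finite and attained, and the tuples that attain it are the \emph{normalized extremizers}.

By \cite{BCCT}, linear changes of variables in $H$ and in the $H_i$ turn any extremizable datum into a \emph{geometric} one. This means that $H_i\subset H$, that $C_i$ is the orthogonal projection $P_i$ onto $H_i$, and that
\[
\sum_{i=1}^m p_iP_i=I .
\]
The constant is then $1$. We fix such a representative and write $P_i^\perp=I-P_i$. Its \emph{independent subspaces} $K_1,\dots,K_{k_0}$ are the non-zero spaces $\bigcap_{i\in J}H_i\cap\bigcap_{i\notin J}H_i^\perp$, $J\subset\{1,\dots,m\}$, and $\Kd$ is the orthogonal complement of their sum.

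Let $\Ext$ be the set of measures
\[
\nu=\nu_1\otimes\cdots\otimes\nu_{k_0}\otimes\mathcal N(b,\Sigma),
\]
where $\nu_k$ is an absolutely continuous probability measure on $K_k$, $b\in\Kd$, and $\Sigma$ is positive definite on $\Kd$ and commutes with every $P_i$. The density $g$ of $\nu$ and the densities $g_i$ of its marginals on the $H_i$ satisfy
\begin{equation}\label{eq:factor}
g(x)=\prod_{i=1}^m g_i(P_ix)^{p_i}.
\end{equation}
Hence $(g_i)$ is a normalized extremizer. Valdimarsson \cite{Vald} showed that there are no others.

On $\Sym(H)$, with the Hilbert-Schmidt norm, consider $\Phi(A)=\sum_i p_iP_iAP_i$. This map is symmetric and non-negative, and
\begin{equation}\label{eq:Phi}
A-\Phi(A)=\sum_i p_iP_iAP_i^\perp,\qquad \langle A,A-\Phi(A)\rangle=\sum_i p_i|P_iAP_i^\perp|^2 .
\end{equation}
So the kernel of $I-\Phi$ is the space $\A$ of symmetric matrices that commute with every $P_i$.

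\begin{definition}
The \emph{spectral gap} $\lambda\in(0,1]$ of the datum is the smallest non-zero eigenvalue of $I-\Phi$ on $\Sym(H)$. If $\Phi=I$, we set $\lambda=1$.
\end{definition}

This is the number called $\lambda_2$ in \cite[Section 3]{Ammari}. Gaps of this kind were used in \cite{KLR} to analyse operator scaling and to estimate Brascamp-Lieb constants.

\subsection{The stability constant}
Christ proved qualitative stability for Young's inequality in \cite{Christ1}, and quantitative stability for a range of exponents in \cite{Christ2}. Bennett and Christ \cite{BC} obtained closeness to Gaussians for general data with $\frac12<p_i<1$. The closest result to ours is that of Ammari \cite{Ammari}: for every extremizable datum, the deficit is at least $c(\mathbf C,p)$ times the squared Hellinger distance to the normalized extremizers. Ammari and Figalli \cite{AF} then proved sharp Gaussian approximation for all Gaussian-stable data, extremizable or not. Neither theorem says how the constant depends on the datum.

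Our main result is the following.

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ with the following property. Let $(\mathbf C,p)$ be an extremizable datum with spectral gap $\lambda$ and $k_0$ independent subspaces. For all probability densities $f_i$ on $H_i$,
\begin{equation}\label{eq:main}
1-\frac{\int_H\prod_{i=1}^m f_i(C_ix)^{p_i}\,dx}{\mathrm{BL}(\mathbf C,p)}\ \ge\ \frac{c\,\lambda}{1+k_0}\,\inf_g\,\min\Big\{1,\sum_{i=1}^m p_i\big\|\sqrt{f_i}-\sqrt{g_i}\big\|_{L^2}^2\Big\},
\end{equation}
where $g$ runs over the normalized extremizers. If $\lambda<1$, then \eqref{eq:main} is false with any constant larger than $2\lambda$ in place of $c\lambda/(1+k_0)$.
\end{theorem}

The sum in \eqref{eq:main} is at most $2\sum_ip_i$. We therefore recover the main theorem of \cite{Ammari}, with $c(\mathbf C,p)=c\lambda/((1+k_0)\sum_ip_i)$. When all extremizers are Gaussian, that is when $k_0=0$, and $\lambda<1$, the best constant in \eqref{eq:main} is determined up to an absolute factor.

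We derive Theorem \ref{thm:main} from a stronger statement about the entropic form of the inequality, due to Carlen and Cordero-Erausquin \cite{CC}. Let $h$ be the differential entropy and let $\dH^2(f,g)=1-\int\sqrt{fg}=\frac12\|\sqrt f-\sqrt g\|_{L^2}^2$. For a probability measure $\mu$ on $H$ with marginals $\mu_i$ on $H_i$, set
\[
\delta(\mu)=\sum_{i=1}^m p_i\,h(\mu_i)-h(\mu),\qquad \dH(\mu,\Ext)=\inf_{\nu\in\Ext}\dH(\mu,\nu).
\]

\begin{theorem}\label{thm:entropy}
There is an absolute constant $c>0$ such that, for every geometric datum and every $\mu$ with finite entropy and finite second moment,
\[
\delta(\mu)\ge\frac{c\,\lambda}{1+k_0}\,\dH^2(\mu,\Ext).
\]
\end{theorem}

The first application is to Young's inequality. We write $A_q^d$ for its sharp constant in $\R^d$.

\begin{corollary}\label{cor:young}
Let $d\ge1$ and let $q_1,q_2,q_3\in(1,\infty)$ satisfy $\sum_jq_j^{-1}=2$. If $f_j\ge0$ and $\|f_j\|_{L^{q_j}(\R^d)}=1$, then
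\[
1-A_q^{-d}\iint f_1(x)f_2(x-y)f_3(y)\,dx\,dy\ \ge\ c\prod_{j=1}^3(q_j-1)\,\inf_g\sum_{j=1}^3\frac1{q_j}\big\|f_j^{q_j/2}-g_j^{q_j/2}\big\|_{L^2}^2 .
\]
Here $g$ runs over the positive Gaussian extremizers with $\|g_j\|_{L^{q_j}}=1$. The constant $c>0$ is absolute and cannot exceed $8$ for any $d$ and $q$.
\end{corollary}

\begin{proof}
Put $p_j=1/q_j$ and $w_j=\sqrt{1-p_j}$. Then $|w|=1$, so $I_3-w\otimes w$ is a projection of rank two with diagonal $(p_j)$. It is therefore the Gram matrix of three vectors $\sqrt{p_j}\,u_j\in\R^2$ with $|u_j|=1$ and
\begin{equation}\label{eq:frame}
\sum_jp_j\,u_j\otimes u_j=I_2,\qquad \sum_j\sqrt{p_j(1-p_j)}\,u_j=0,\qquad \sin^2\theta_{ij}=\frac{1-p_k}{p_ip_j}\in(0,1).
\end{equation}
Here $\theta_{ij}$ is the angle between $u_i$ and $u_j$, and $\{i,j,k\}=\{1,2,3\}$. Any two triples of distinct lines in the plane are linearly equivalent. Thus Young's datum is equivalent to the geometric datum $H_j=u_j\otimes\R^d\subset\R^2\otimes\R^d$. Since $P_1$ and $P_2$ have no common eigenvector, $k_0=0$.

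For $d=1$, the map $\Phi$ acts on a three-dimensional space and fixes $I_2$. Its trace is $\sum_jp_j=2$ and its determinant is $2p_1p_2p_3\prod_{i<j}\sin^2\theta_{ij}=2\prod_j(q_j-1)$. Its eigenvalues are therefore $1,1-\lambda,\lambda$, with
\begin{equation}\label{eq:younggap}
\lambda\le\tfrac12,\qquad \lambda(1-\lambda)=2\prod_j(q_j-1).
\end{equation}
For $d>1$, the map $\Phi$ acts in the same way on the first factor of $\Sym(\R^2)\otimes\Sym(\R^d)$, and it vanishes on tensor products of antisymmetric matrices. So $\lambda$ is unchanged and $\A=I_2\otimes\Sym(\R^d)$. Apply Theorem \ref{thm:main} to $(f_j^{q_j})$, noting that the sum in \eqref{eq:main} is at most $4$.
\end{proof}

The second application is to the entropy power inequality. It is not stable in relative entropy or in Wasserstein distance \cite{CFP}. Quantitative bounds hold under log-concavity assumptions \cite{CFP,EM}, and qualitative $L^1$ stability in fixed dimension was recently proved by El Fartass, Gavalakis and Kontoyiannis \cite{EGK}. Because Theorem \ref{thm:entropy} is linear in $\lambda$, it survives the limit that leads from Young's inequality to this one.

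\begin{corollary}\label{cor:epi}
Let $X,Y$ be independent random vectors in $\R^d$ with densities $f_X,f_Y$ and finite entropies, and let $0<\alpha<1$. Then
\[
h\big(\sqrt\alpha X+\sqrt{1-\alpha}\,Y\big)-\alpha h(X)-(1-\alpha)h(Y)\ \ge\ c\,\alpha(1-\alpha)\inf_{a,b,\Sigma}\Big[\dH^2\big(f_X,\mathcal N(a,\Sigma)\big)+\dH^2\big(f_Y,\mathcal N(b,\Sigma)\big)\Big],
\]
with $c>0$ absolute.
\end{corollary}

\begin{proof}
Call the left-hand side $\delta_\alpha(X,Y)$, and suppose first that $X$ and $Y$ are bounded. Take the datum \eqref{eq:frame} with $p=(1-\varepsilon\alpha,\,1-\varepsilon(1-\alpha),\,\varepsilon)$. By \eqref{eq:younggap}, $\lambda\ge2\varepsilon(1-\varepsilon)\alpha(1-\alpha)$. Since $\cos\theta_{12}=O(\varepsilon)$, we may assume that $(u_1,u_2)$ tends to the standard basis as $\varepsilon\to0$.

Put $c_j=\sqrt{(1-\varepsilon)/p_j}=1+O(\varepsilon)$. Define $W\in\R^2\otimes\R^d$ by $\langle u_1,W\rangle=c_1X$ and $\langle u_2,W\rangle=c_2Y$. By \eqref{eq:frame}, $\langle u_3,W\rangle=-(\sqrt\alpha X+\sqrt{1-\alpha}\,Y)$. Hence the law $\mu_\varepsilon$ of $W$ satisfies
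\[
\delta(\mu_\varepsilon)=\varepsilon\,\delta_\alpha(X,Y)+d\big(\log\sin\theta_{12}-\varepsilon\alpha\log c_1-\varepsilon(1-\alpha)\log c_2\big)=\varepsilon\,\delta_\alpha(X,Y)+O(d\varepsilon^2).
\]
The set $\Ext=\{\mathcal N(a,\Sigma)\otimes\mathcal N(b,\Sigma)\}$ does not depend on $\varepsilon$, and $\mu_\varepsilon$ converges in $L^1$ to the law of $(X,Y)$. Apply Theorem \ref{thm:entropy}, divide by $\varepsilon$ and let $\varepsilon\to0$. The claim follows because $\dH$ decreases under marginalization.

In general, let $X_R,Y_R$ be $X,Y$ conditioned on the ball of radius $R$. Their densities converge in $L^1$, and their entropies converge, to those of $X,Y$. We have $\mathbb P(|X|>R)\,h(X\mid|X|>R)\to0$, and likewise for $Y$. Now condition the sum on the indicators of $\{|X|>R\}$ and $\{|Y|>R\}$. Conditioning lowers entropy and adding an independent vector raises it, so $\limsup_R\delta_\alpha(X_R,Y_R)\le\delta_\alpha(X,Y)$.
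\end{proof}

\begin{remark}
We do not know whether the factor $1+k_0$ in Theorems \ref{thm:main} and \ref{thm:entropy} can be removed. The conjecture of B\"or\"oczky, Fodor and Hug mentioned in \cite{Ammari} concerns a quantity other than $\lambda$, and it is not settled here.
\end{remark}

\subsection{Structure of the paper}
A Taylor expansion of the deficit leaves remainders that are not small compared with $\lambda$. We work instead with an exact formula along the heat flow. Section \ref{sec:flow} recalls this formula and uses it to split off the independent subspaces. The formula carries a weight, which gives little information where it is small. In Section \ref{sec:gap} we control the weight, and apply the spectral gap, for densities that are almost log-convex. Any density has this property on short time windows of the heat flow. In Section \ref{sec:proof} we sum over the windows, prove both theorems and establish sharpness.

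The stochastic representation of the entropy goes back to F\"ollmer. Lehec \cite{Lehec} applied it to the Brascamp-Lieb inequality, and Eldan and Mikulincer \cite{EM} to stability. The use of Hermite expansions, and the passage from local to global stability along the Ornstein-Uhlenbeck flow, follow \cite{Ammari}; see also \cite{DEFFL}.

\medskip\noindent\textbf{Notation.} From now on the datum is geometric. The letters $c,C$ stand for positive \emph{absolute} constants, whose values may change from line to line. The standard Gaussian measure is $\gamma$, the relative entropy is $D(\cdot\|\cdot)$, and $|\cdot|$ is the Euclidean norm of a vector or a tensor. We write $\Pi$ for the orthogonal projection of $\Sym(H)$ onto $\A$. We write $\Pi_0$ for the orthogonal projection of $L^2(\gamma)$ onto
\[
\mathcal T=\big\{x\mapsto\langle\beta,x\rangle+\tfrac12(\langle Sx,x\rangle-\Tr S):\ \beta\in H,\ S\in\A\big\}.
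\]

\section{The deficit along the heat flow}\label{sec:flow}

\subsection{An exact formula}
Let $\mu=f\gamma$ have finite entropy and finite second moment, so that $D(\mu\|\gamma)<\infty$. Let $B$ be a standard Brownian motion in $H$, with filtration $(\F_t)$. For $0<t<1$, set
\[
F(t,x)=\int f(x+\sqrt{1-t}\,y)\,d\gamma(y),\qquad M_t=F(t,B_t),\qquad v_t=\nabla\log F(t,B_t).
\]
Then $M_t=\E[f(B_1)\mid\F_t]$ and $dM_t=M_t\langle v_t,dB_t\rangle$.

Take independent $X\sim\mu$ and $G\sim\gamma$, and put $X_t=tX+\sqrt{t(1-t)}\,G$ and $V_t=(X-X_t)/(1-t)$. The law of $X_t$ has density $F(t,\cdot)$ with respect to that of $B_t$. Differentiating $F$ gives
\begin{equation}\label{eq:hess}
\nabla\log F(t,X_t)=\E[V_t\mid X_t],\qquad \nabla^2\log F(t,X_t)=\mathrm{Cov}(V_t\mid X_t)-\frac I{1-t}\ge-\frac{I}{1-t}.
\end{equation}
For $0<\tau\le1$, let $\mu^\tau$ be the law of $\sqrt\tau X+\sqrt{1-\tau}\,G$. De Bruijn's identity (see \cite{Lehec}) reads
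\begin{equation}\label{eq:debruijn}
D(\mu^\tau\|\gamma)=\frac12\int_0^\tau\E\big|\E[V_t\mid X_t]\big|^2\,dt .
\end{equation}
Since $\sum_ip_iP_i=I$, we have $\delta(\mu)=D(\mu\|\gamma)-\sum_ip_iD(\mu_i\|\gamma)$. Apply \eqref{eq:debruijn} to $\mu$ and to each marginal. By Pythagoras' theorem,
\begin{equation}\label{eq:deficit}
\delta(\mu^\tau)=\frac12\sum_ip_i\int_0^\tau\E\big|\E[P_iV_t\mid X_t]-\E[P_iV_t\mid P_iX_t]\big|^2dt=\frac12\sum_ip_i\int_0^\tau\E\big[M_t|P_iv_t-u^i_t|^2\big]dt,
\end{equation}
where $u_t^i\in H_i$ is a function of $t$ and $P_iB_t$. In particular, $0\le\delta(\mu^\tau)\le\delta(\mu)$.

\subsection{Independent subspaces}

\begin{lemma}\label{lem:indep}
Let $K\ne H$ be an independent subspace, and write $X=(\xi,Y)\in K\oplus K^\perp$. Then the mutual information satisfies $I(\xi;Y)\le\delta(\mu)/\lambda$. The datum induced on $K^\perp$ has spectral gap at least $\lambda$, and the deficit of $Y$ for that datum is at most $\delta(\mu)$.
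\end{lemma}

\begin{proof}
Let $J=\{i:K\subset H_i\}$. Then $\sum_{i\in J}p_i=1$, and $K\perp H_i$ for $i\notin J$. Every element of $\A$ preserves $K$ and $K^\perp$. Extending matrices on $K^\perp$ by zero therefore shows that the induced gap is at least $\lambda$.

For the same reason, $A=a\otimes y+y\otimes a$ is orthogonal to $\A$ whenever $a\in K$ is a unit vector and $y\in K^\perp$. By \eqref{eq:Phi},
\begin{equation}\label{eq:W}
2\lambda|y|^2\le\sum_{i\in J}p_i|P_i^\perp y|^2+\sum_{i\notin J}p_i|P_iy|^2=2\sum_{i\notin J}p_i|P_iy|^2 .
\end{equation}
The chain rule for entropy gives
\begin{equation}\label{eq:chain}
\delta(\mu)=\sum_{i\in J}p_i\,h(P_iY\mid\xi)+\sum_{i\notin J}p_i\,h(P_iY)-h(Y\mid\xi).
\end{equation}
This exceeds the deficit of $Y$ by $I(\xi;Y)-\sum_{i\in J}p_iI(\xi;P_iY)$, which is non-negative.

Now define $Y_t$ and $V_t$ from $Y$ as above, with noise independent of $X$. Put $w_t=\E[V_t\mid Y_t,\xi]$ and $\bar w_t=\E[V_t\mid Y_t]$. Apply \eqref{eq:debruijn} to each term of \eqref{eq:chain}, conditionally on $\xi$ where needed. This gives
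\[
2\delta(\mu)=\int_0^1\Big(\sum_{i\in J}p_i\,\E\big|P_iw_t-\E[P_iw_t\mid P_iY_t,\xi]\big|^2+\sum_{i\notin J}p_i\,\E\big|P_iw_t-\E[P_iw_t\mid P_iY_t]\big|^2\Big)dt .
\]
Drop the first sum. In the second, conditioning on $Y_t$ instead of $P_iY_t$ can only lower each term. By \eqref{eq:W} and \eqref{eq:debruijn},
\[
2\delta(\mu)\ge\int_0^1\sum_{i\notin J}p_i\,\E|P_i(w_t-\bar w_t)|^2dt\ge\lambda\int_0^1\E|w_t-\bar w_t|^2dt=2\lambda\,I(\xi;Y).\qedhere
\]
\end{proof}

\section{The spectral gap}\label{sec:gap}

Throughout this section we assume that $k_0=0$. The first lemma explains why the gap on matrices also governs tensors of higher order.

\begin{lemma}\label{lem:korn}
Let $T$ be a symmetric $k$-tensor on $H$ with $k\ge3$, and let $\Pi$ act on its first two indices. Then $|T-\Pi T|\ge\frac3{32}|T|$.
\end{lemma}

\begin{proof}
Let $\mathcal G\subset O(H)$ be the compact group generated by the reflections $2P_i-I$, with its Haar probability measure. Then $\Pi=\int g\otimes g\,dg$. Put $\varepsilon=|T-\Pi T|$, and let operators act on the first three indices of $T$.

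For $g\in\mathcal G$, the orthogonal map $g\otimes g\otimes I$ fixes $\Pi T$, so it moves $T$ by at most $2\varepsilon$. Since $T$ is symmetric, the same holds for $h\otimes I\otimes h$ with $h\in\mathcal G$. The commutator of these two maps is $ghg^{-1}h^{-1}\otimes I\otimes I$, and it moves $T$ by at most $8\varepsilon$. Averaging over $g$ and $h$,
\[
|T-(U\otimes I\otimes I)T|\le8\varepsilon,\qquad U=\iint ghg^{-1}h^{-1}\,dg\,dh .
\]
Consider an irreducible subspace of $H\otimes\mathbb C$, of dimension $r$ and character $\chi$. On this subspace, Schur's lemma gives $\int ghg^{-1}dg=\chi(h)I/r$ and $\int\chi(h)h^{-1}dh=I/r$, so $U=r^{-2}I$. If $r=1$, the $P_i$ have a common complex eigenvector. Its real and imaginary parts lie in an independent subspace, which is excluded. Hence $\|U\|_{\mathrm{op}}\le\frac14$ and $\frac34|T|\le8\varepsilon$.
\end{proof}

The next lemma will control the weight $M_t$ in \eqref{eq:deficit} from below. It adapts to semi-convex functions the idea behind the lower deviation inequality of Paouris and Valettas \cite{PV}. We use the convex function
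\[
\Psi(s)=s^{-2}-3+2s=(1-s^{-1})^2(1+2s),\qquad s>0 .
\]
Each of $(s^{-1}-1)^2$, $\log^2s$ and $s-1-\log s$ is at most $C\Psi(s)$.

\begin{lemma}\label{lem:tails}
There is an absolute constant $\varepsilon_0>0$ such that the following holds in every dimension. Let $g$ be of class $C^2$, with $\nabla^2g\ge-\frac18I$ and $\int e^g\,d\gamma=1$. If $\eta=1-\int e^{g/2}d\gamma\le\varepsilon_0$, then $\int\Psi(e^g)\,d\gamma\le C\eta$.
\end{lemma}

\begin{proof}
We have $\int(e^{g/2}-1)^2d\gamma=2\eta$. So, if $\varepsilon_0$ is small enough,
\[
\gamma(g\le1)\ge e^{-1/2},\qquad \int e^{-8\max\{g,-1\}}d\gamma\le e^{1/2}.
\]
Fix $u>1$ and put $s=2/(u+1)$. Suppose that $g(x)\le1$ and $g(y)\le-u$, and let $z=(1-s)x+sy$. Semi-convexity gives $g(z)\le-1+\frac1{16}s(1-s)|x-y|^2$, and therefore
\[
8\max\{g(z),-1\}+\tfrac12|z|^2\le-8+\tfrac12(1-s)|x|^2+\tfrac12s|y|^2 .
\]
By the Pr\'ekopa-Leindler inequality,
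\[
\int e^{-8\max\{g,-1\}}d\gamma\ge e^8\,\gamma(g\le1)^{1-s}\,\gamma(g\le-u)^s .
\]
Thus $\gamma(g\le-u)\le e^{-7(u+1)/2}$, and so $\int e^{-2g}d\gamma\le C$.

We may assume that $\eta>0$. Let $N=\lfloor\varepsilon_0/\eta\rfloor$. The function $g(x_1)+\dots+g(x_N)$ also satisfies the hypotheses, because $1-(1-\eta)^N\le\varepsilon_0$. Hence $(\int e^{-2g}d\gamma)^N\le C$. It follows that $\int\Psi(e^g)d\gamma=\int e^{-2g}d\gamma-1\le C\eta$.
\end{proof}

We recall two standard facts. The Burkholder-Davis-Gundy inequality holds in Hilbert spaces with absolute constants \cite{MR}: a continuous martingale $N$ with $N_0=0$ satisfies $c\,\E\langle N\rangle_1^2\le\E\|N_1\|^4\le C\,\E\langle N\rangle_1^2$. Next, let $\mathcal J$ be the projection onto the sum of the first two Wiener chaoses. Hypercontractivity \cite{Janson} gives $\|\mathcal Jw\|_4\le3\|\mathcal Jw\|_2$. By duality and H\"older's inequality,
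\begin{equation}\label{eq:hyper}
\|\mathcal Jw\|_2\le3\|w\|_{4/3}\le3\|w\|_1^{1/2}\|w\|_2^{1/2}.
\end{equation}
The same bound holds for $\Pi_0$.

\begin{proposition}\label{prop:window}
Let $g$ and $\eta$ be as in Lemma \ref{lem:tails}, and let $M$ and $v$ be associated with $f=e^g$. Let $u^i$ be any $H_i$-valued process that is a measurable function of time and of the path $P_iB$. Put
\[
\Delta=\frac1\lambda\sum_ip_i\int_0^1\E\big[M_t|P_iv_t-u_t^i|^2\big]dt .
\]
Write $\Pi_0g=\langle\beta,x\rangle+\frac12(\langle Sx,x\rangle-\Tr S)$. Then $\eta\le\E\int_0^1|v_t|^2dt$ and
\[
\E\int_0^1|v_t-\beta-SB_t|^2\,dt\le C\big(\sqrt{\Delta\eta}+\eta^{3/2}\big).
\]
\end{proposition}

\begin{proof}
We may assume that $\Delta<\infty$.

\medskip\noindent\textbf{Step 1 (Moments).} Let $Q_t=\int_0^t|v_r|^2dr$ and $Q=Q_1$. By It\^o's formula,
\begin{equation}\label{eq:ito}
\log M_t=\int_0^t\langle v_r,dB_r\rangle-\tfrac12Q_t .
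\end{equation}
By Jensen's inequality and Lemma \ref{lem:tails}, $\E\Psi(M_\sigma)\le C\eta$ for every stopping time $\sigma\le1$. If $Q_\sigma$ is bounded, \eqref{eq:ito} gives
\[
\E Q_\sigma=2\,\E[M_\sigma-1-\log M_\sigma],\qquad \E Q_\sigma^2\le8\,\E Q_\sigma+8\,\E\log^2M_\sigma .
\]
Let $\sigma$ increase to $1$. Also apply Doob's inequality to the submartingale $(M_t^{-1}-1)_+$, and call its supremum $W$. We obtain
\begin{equation}\label{eq:moments}
\E Q+\E Q^2+\E W^2\le C\eta .
\end{equation}
The first claim follows from $\E Q=-2\int g\,d\gamma\ge4\int(1-e^{g/2})d\gamma=4\eta$.

\medskip\noindent\textbf{Step 2 (Hermite expansion).} For a symmetric $k$-tensor $T$, let $I_k(T;t)$ be the multiple Wiener-It\^o integral of $T\one_{[0,t]^k}$. It is a Hermite polynomial in $B_t$, with second moment $k!\,t^k|T|^2$. Since $\log M_t$ is a square integrable function of $B_t$, we can write $\log M_t=\sum_{k\ge0}I_k(T^k_t;t)/k!$ with symmetric tensors $T_t^k$. Note that $\beta=T^1_1$ and $S=\Pi T_1^2$.

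For almost every $t$ we have $v_t\in L^2$, and differentiating the expansion gives
\[
v_t=T_t^1+\int_0^t\Gamma_{t,r}\,dB_r,\qquad \Gamma_{t,r}=\sum_{k\ge2}\frac{I_{k-2}(T^k_t;r)}{(k-2)!}\in\Sym(H),
\]
where the first two indices of $T_t^k$ are left free. Put $\Gamma^\perp=\Gamma-\Pi\Gamma$. Applying Lemma \ref{lem:korn} in each chaos gives $\E|\Gamma_{t,r}-\Pi T_t^2|^2\le C\,\E|\Gamma_{t,r}^\perp|^2$. By It\^o's isometry,
\begin{equation}\label{eq:a}
\E\int_0^1\big|v_t-T_t^1-(\Pi T_t^2)B_t\big|^2dt\le Ca,\qquad a:=\int_0^1\!\!\int_0^t\E|\Gamma^\perp_{t,r}|^2\,dr\,dt .
\end{equation}

\medskip\noindent\textbf{Step 3 (Test processes).} We show that $a\le C\sqrt{\Delta\eta}$. Since $I-\Phi$ is invertible on $\A^\perp$, we may define
\[
L_{t,r}=\lambda(I-\Phi)^{-1}\Gamma^\perp_{t,r},\qquad Z^i_t=\int_0^tP_iL_{t,r}P_i^\perp\,dB_r,\qquad R=\sum_ip_i\int_0^1|Z_t^i|^2dt .
\]
By \eqref{eq:Phi} and the definition of $\lambda$,
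\begin{equation}\label{eq:test}
\sum_ip_iZ_t^i=\lambda\int_0^t\Gamma^\perp_{t,r}\,dB_r,\qquad \sum_ip_i|P_iL_{t,r}P_i^\perp|^2\le\lambda|\Gamma_{t,r}|^2 .
\end{equation}
Stop all the stochastic integrals at $r\wedge t$, and regard $t$ and $i$ as coordinates. This exhibits $(v_t-T_t^1)_t$ and $(\sqrt{p_i}Z^i_t)_{i,t}$ as the terminal values of two continuous Hilbert-valued martingales in $r$. By \eqref{eq:test}, the quadratic variation of the second is at most $\lambda$ times that of the first. It\^o's isometry, the Burkholder-Davis-Gundy inequality and \eqref{eq:moments} give
\[
\E R\le\lambda\,\E Q\le C\lambda\eta,\qquad \E R^2\le C\lambda^2\,\E Q^2\le C\lambda^2\eta .
\]
Since $M_t^{-1}\le1+W$, the Cauchy-Schwarz inequality yields
\begin{equation}\label{eq:cost}
\sum_ip_i\int_0^1\E\big[M_t^{-1}|Z_t^i|^2\big]dt\le\E[R(1+W)]\le C\lambda\eta .
\end{equation}

The variable $Z_t^i$ is an integral against $P_i^\perp B$. Every square integrable function of the path $P_iB$ is a constant plus an integral against $P_iB$. Hence $\E[Z_t^i\mid P_iB]=0$. For almost every $t$, the product $\langle P_iv_t-u_t^i,Z_t^i\rangle$ is integrable by \eqref{eq:cost}, and so is $\langle v_t,Z_t^i\rangle$. Thus $\langle u_t^i,Z_t^i\rangle$ is integrable, and its mean is zero. By \eqref{eq:test} and \eqref{eq:cost},
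\[
\lambda a=\sum_ip_i\int_0^1\E\langle v_t,Z_t^i\rangle\,dt=\sum_ip_i\int_0^1\E\langle P_iv_t-u_t^i,Z_t^i\rangle\,dt\le(\lambda\Delta)^{1/2}(C\lambda\eta)^{1/2}.
\]

\medskip\noindent\textbf{Step 4 (The coefficients are almost constant in time).} Apply $\mathcal J$ to \eqref{eq:ito} at time $1$:
\[
\int_0^1\langle T_1^1+T_1^2B_t,dB_t\rangle=\int_0^1\langle T_t^1+T_t^2B_t,dB_t\rangle-\tfrac12\mathcal JQ .
\]
By \eqref{eq:hyper} and \eqref{eq:moments},
\[
\int_0^1\big(|T_t^1-T_1^1|^2+t\,|T_t^2-T_1^2|^2\big)dt=\tfrac14\|\mathcal JQ\|_2^2\le C\eta^{3/2}.
\]
Together with \eqref{eq:a} and Step 3, this proves the proposition.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:entropy}}\label{sec:proof}

Set $t_k=1-(19/20)^k$ for $k\ge0$. For $\mu=f\gamma$, let $e^{g_0}=F(t_2,\sqrt{t_2}\,\cdot)$ be the density of $\mu^{t_2}$ with respect to $\gamma$. The next proposition makes no convexity assumption on $f$.

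\begin{proposition}\label{prop:sum}
There is an absolute constant $\varepsilon_1\in(0,\varepsilon_0]$ such that, if $k_0=0$ and $\dH^2(\mu,\gamma)\le\varepsilon_1$, then
\[
\dH^2(\mu,\gamma)\le C\Big(\frac{\delta(\mu)}\lambda+\|\Pi_0g_0\|_{L^2(\gamma)}^2\Big).
\]
\end{proposition}

\begin{proof}
We choose $\varepsilon_1$ in Step 2. Until then, no constant depends on it. We write $\E_k=\E[\,\cdot\mid\F_{t_k}]$.

\medskip\noindent\textbf{Step 1 (Windows).} For $b\in[t_k,t_{k+2}]$, put $\eta_k(b)=1-\E_k\sqrt{M_b/M_{t_k}}$. This is continuous and non-decreasing in $b$, and it vanishes at $t_k$. Let $b_k\in(t_k,t_{k+2}]$ be the largest $b$ with $\eta_k(b)\le\varepsilon_1$, and put $\eta_k=\eta_k(b_k)$. Both are $\F_{t_k}$-measurable. If $b_k<t_{k+2}$, then $\eta_k=\varepsilon_1$. By hypothesis, $b_0=t_2$.

Condition on $\F_{t_k}$ and rescale $[t_k,b_k]$ to $[0,1]$. Then $M_{b_k}/M_{t_k}$ has the form $e^{g}$, evaluated at a standard Gaussian vector. By \eqref{eq:hess},
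\[
\nabla^2g\ge-\frac{b_k-t_k}{1-b_k}\,I\ge-\Big(\frac{400}{361}-1\Big)I\ge-\frac18I .
\]
So Proposition \ref{prop:window} applies, with the processes $u^i$ of \eqref{eq:deficit}. It provides $\F_{t_k}$-measurable coefficients $\beta_k,S_k$ such that $\ell^k_t=\beta_k+S_k(B_t-B_{t_k})$ satisfies
\begin{equation}\label{eq:win}
d_k:=\E_k\int_{t_k}^{b_k}|v_t-\ell_t^k|^2dt\le C\big(\sqrt{\Delta_k\eta_k}+\eta_k^{3/2}\big),\qquad \eta_k\le\E_k\int_{t_k}^{b_k}|v_t|^2dt,
\end{equation}
where
\[
\Delta_k=\frac1\lambda\sum_ip_i\,\E_k\int_{t_k}^{t_{k+2}}\frac{M_t}{M_{t_k}}\,|P_iv_t-u^i_t|^2dt .
\]

Let $N\in\{1,2,\dots,\infty\}$ be the first $k$ such that $M_{t_k}\notin[\frac12,2]$ or $b_k<t_{k+2}$. Define the $\F_{t_k}$-measurable events
\[
\Omega_k=\{N\ge k\}\cap\{M_{t_k}\in[\tfrac12,2]\},\qquad \Omega_k'=\Omega_k\cap\{b_k\ge t_{k+1}\}.
\]
Then $\Omega_{k+1}\subset\{N>k\}\subset\Omega_k'$, and $b_k=t_{k+2}$ on $\{N>k\}$. Set
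\[
D_k=\E[\one_{\Omega_k}d_k],\qquad \mathcal S_l=\sum_{k\le l}\E[\one_{\Omega_k}\eta_k]<\infty .
\]
Almost every time lies in at most two of the intervals $[t_k,t_{k+2}]$. So \eqref{eq:deficit} gives $\sum_k\E[\one_{\Omega_k}\Delta_k]\le8\delta(\mu)/\lambda$. By \eqref{eq:win} and the Cauchy-Schwarz inequality,
\begin{equation}\label{eq:sumD}
\sum_{k\le l}D_k\le C\Big(\sqrt{\mathcal S_l\,\delta(\mu)/\lambda}+\sqrt{\varepsilon_1}\,\mathcal S_l\Big).
\end{equation}

\medskip\noindent\textbf{Step 2 (Comparing consecutive windows).} Let $\ell_t=\beta+S(B_t-B_{t_k})$ be any process with $\F_{t_k}$-measurable coefficients. Then $\E_k|\ell_t|^2=|\beta|^2+(t-t_k)|S|^2$. Since $t_{k+1}-t_k=(1-t_k)/20$,
\begin{equation}\label{eq:affine}
\E_k\int_{t_k}^{t_{k+1}}|\ell_t|^2dt\ge\frac1{400}\,\E_k\int_{t_k}^1|\ell_t|^2dt .
\end{equation}
Put $x_k^2=\E[\one_{\Omega_k'}\int_{t_k}^1|\ell^k_t|^2dt]$. By \eqref{eq:affine}, $x_0^2\le400\,\E\int_0^{t_2}|\ell^0_t|^2dt=400\|\Pi_0g_0\|_2^2$.

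On $\Omega'_{k+1}$, the interval $[t_{k+1},t_{k+2}]$ lies in both $[t_k,b_k]$ and $[t_{k+1},b_{k+1}]$. Apply \eqref{eq:affine}, at level $k+1$, to $\ell^{k+1}-\ell^k$, and compare both processes with $v$ on this interval. This gives
\[
\E\Big[\one_{\Omega'_{k+1}}\int_{t_{k+1}}^1|\ell_t^{k+1}-\ell_t^k|^2dt\Big]\le800\,(D_k+D_{k+1}).
\]
Applying \eqref{eq:affine} to $\ell^k$ gives
\[
\E\Big[\one_{\Omega'_k}\int_{t_{k+1}}^1|\ell^k_t|^2dt\Big]\le\rho^2x_k^2,\qquad \rho^2=\frac{399}{400}.
\]
By the triangle inequality, $x_{k+1}\le\rho x_k+C\sqrt{D_k+D_{k+1}}$. Since $\rho<1$,
\begin{equation}\label{eq:sumx}
\sum_{k\le l}x_k^2\le C\Big(x_0^2+\sum_{k\le l}D_k\Big).
\end{equation}

The second inequality in \eqref{eq:win} gives $\E[\one_{\Omega_k'}\eta_k]\le2D_k+2x_k^2$. The event $\Omega_k\setminus\Omega_k'$ is empty for $k=0$. For $k\ge1$ it is contained in $\Omega'_{k-1}$, and on it $[t_k,b_k]\subset[t_{k-1},b_{k-1}]$. Hence $\E[\one_{\Omega_k\setminus\Omega_k'}\eta_k]\le2D_{k-1}+2x_{k-1}^2$. Summing over $k$ and using \eqref{eq:sumD} and \eqref{eq:sumx},
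\[
\mathcal S_l\le C\Big(x_0^2+\sqrt{\mathcal S_l\,\delta(\mu)/\lambda}+\sqrt{\varepsilon_1}\,\mathcal S_l\Big).
\]
We now fix $\varepsilon_1\le\varepsilon_0$ so that $C\sqrt{\varepsilon_1}\le\frac12$ here. Absorbing the last term and letting $l\to\infty$,
\begin{equation}\label{eq:S}
\mathcal S:=\sum_{k\ge0}\E[\one_{\Omega_k}\eta_k]\le C\Big(\|\Pi_0g_0\|_2^2+\frac{\delta(\mu)}\lambda\Big).
\end{equation}

\medskip\noindent\textbf{Step 3 (Back to the Hellinger distance).} Let $Y=M_{t_N}$, with $t_\infty=1$. Then $\E Y=1$ and, by telescoping,
\[
\tfrac12\,\E(\sqrt Y-1)^2=1-\E\sqrt Y=\sum_{k\ge0}\E\big[\one_{\{N>k\}}\sqrt{M_{t_k}}\,\eta_k(t_{k+1})\big]\le\sqrt2\,\mathcal S .
\]
If $Y\notin[\frac12,2]$, then $\sqrt Y\le C(\sqrt Y-1)^2$. If $N=k<\infty$ and $Y\in[\frac12,2]$, then $\Omega_k$ occurs and $\eta_k=\varepsilon_1$. The latter case therefore has total probability at most $\mathcal S/\varepsilon_1$. Consequently,
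\[
\dH^2(\mu,\gamma)=1-\E\sqrt{M_1}\le1-\E\sqrt Y+\E\big[\one_{\{N<\infty\}}\sqrt Y\big]\le C\mathcal S,
\]
and we conclude by \eqref{eq:S}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:entropy}]
\mbox{}

\medskip\noindent\textbf{Step 1 (Removing the independent subspaces).} Let $\mu_{\mathrm{dep}}$ be the marginal of $\mu$ on $\Kd$. Let $\bar\mu$ be the product of $\mu_{\mathrm{dep}}$ and the marginals of $\mu$ on $K_1,\dots,K_{k_0}$. Applying Lemma \ref{lem:indep} to $K_1,K_2,\dots$ in turn gives
\[
2\dH^2(\mu,\bar\mu)\le D(\mu\|\bar\mu)\le k_0\,\delta(\mu)/\lambda .
\]
If $\Kd=\{0\}$, then $\bar\mu\in\Ext$ and we are done. Otherwise, the datum induced on $\Kd$ has no independent subspace. By the same lemma, its gap is at least $\lambda$ and the deficit of $\mu_{\mathrm{dep}}$ is at most $\delta(\mu)$. By the triangle inequality for $\dH$, it suffices to treat the case $k_0=0$. In that case $\Ext=\{\mathcal N(b,\Sigma):b\in H,\ \Sigma\in\A,\ \Sigma>0\}$.

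\medskip\noindent\textbf{Step 2 (Local to global).} It suffices to prove the theorem when $\dH^2(\mu,\Ext)\le\varepsilon_2$, for some absolute constant $\varepsilon_2\in(0,\varepsilon_1]$. Indeed, $\tau\mapsto\mu^\tau$ is continuous in $L^1$, and $\mu^\tau\to\gamma$ as $\tau\to0$. If $\dH^2(\mu,\Ext)>\varepsilon_2$, there is thus a $\tau$ with $\dH^2(\mu^\tau,\Ext)=\varepsilon_2$. Then
\[
\delta(\mu)\ge\delta(\mu^\tau)\ge c\lambda\varepsilon_2\ge c\lambda\varepsilon_2\,\dH^2(\mu,\Ext).
\]

\medskip\noindent\textbf{Step 3 (The local estimate).} Let $\eta=\dH^2(\mu,\Ext)\le\varepsilon_2$. The square root of a Gaussian density tends weakly to zero in $L^2$ when its parameters degenerate. So the infimum is attained, say at $\mathcal N(b,\Sigma)$. The map $x\mapsto\Sigma^{-1/2}(x-b)$ preserves $\delta$, $\dH$ and $\Ext$. We may therefore assume that $\gamma$ is a nearest point.

Write $\mu=(1+\psi)^2\gamma$ with $\psi\ge-1$, so that $\|\psi\|_{L^2(\gamma)}^2=2\eta$. Differentiating $\dH^2(\mu,\mathcal N(s\beta,I+sS))$ at $s=0$, for $\beta\in H$ and $S\in\A$, shows that $\Pi_0\psi=0$.

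Let $U\varphi(x)=\int\varphi(\sqrt{t_2}\,x+\sqrt{1-t_2}\,y)\,d\gamma(y)$. This operator contracts $L^1(\gamma)$ and $L^2(\gamma)$, and it commutes with $\Pi_0$. Since $e^{g_0}=1+2U\psi+U(\psi^2)$, we have
\[
w:=g_0-2U\psi=U(\psi^2)-(e^{g_0}-1-g_0).
\]
Lemma \ref{lem:tails} applies to $g_0$, because $\nabla^2g_0\ge-\frac18I$ and $\dH^2(\mu^{t_2},\gamma)\le\eta$. It shows that $\|g_0\|_2^2$ and $\|e^{g_0}-1-g_0\|_1$ are at most $C\eta$. The first expression for $w$ gives $\|w\|_2\le C\sqrt\eta$, and the second gives $\|w\|_1\le C\eta$. By \eqref{eq:hyper},
\[
\|\Pi_0g_0\|_2^2=\|\Pi_0w\|_2^2\le C\eta^{3/2}.
\]
Proposition \ref{prop:sum} now reads $\eta\le C(\delta(\mu)/\lambda+\eta^{3/2})$. If $\varepsilon_2$ is small enough, this gives $\eta\le C\delta(\mu)/\lambda$.
\end{proof}

\begin{proof}[Proof of the inequality in Theorem \ref{thm:main}]
Both sides of \eqref{eq:main} are invariant under the changes of variables of Section \ref{sec:BL}, so we may take the datum geometric. By truncation and monotone convergence, we may assume that the $f_i$ are bounded and compactly supported. Put $\Lambda=\int\prod_if_i(P_ix)^{p_i}dx\le1$. If $\Lambda<\frac12$, there is nothing to prove, since $\lambda\le1$.

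Otherwise, let $\mu$ have density $f=\Lambda^{-1}\prod_i(f_i\circ P_i)^{p_i}$, which is bounded and compactly supported. Computing $h(\mu)$ gives
\[
\delta(\mu)=-\log\Lambda-\sum_ip_iD(\mu_i\|f_i)\le-\log\Lambda\le2(1-\Lambda).
\]
Let $\nu\in\Ext$ have density $g$ and marginals $g_i$, and put $\Theta=\sum_ip_i\,\dH^2(f_i,g_i)$. Use \eqref{eq:factor} and apply the Brascamp-Lieb inequality to the functions $\sqrt{f_ig_i}$:
\[
\sqrt\Lambda\,\big(1-\dH^2(\mu,\nu)\big)=\int\prod_i\big(\sqrt{f_ig_i}\,\big)^{p_i}(P_ix)\,dx\le\prod_i\Big(\int\sqrt{f_ig_i}\Big)^{p_i}\le e^{-\Theta}.
\]
Therefore $\frac12\min\{1,\Theta\}\le1-e^{-\Theta}\le(1-\Lambda)+\dH^2(\mu,\nu)$. Take the infimum over $\nu$ and apply Theorem \ref{thm:entropy}.
\end{proof}

It remains to show that the dependence on $\lambda$ cannot be improved. The same example shows that the exponent $2$ in \eqref{eq:main} is optimal.

\begin{proof}[Proof of the last assertion of Theorem \ref{thm:main}]
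In this proof, the constants implied by $O(\cdot)$ may depend on the datum. Let $\lambda<1$. Choose $A\in\Sym(H)$ with $A\perp\A$, $|A|=1$ and $\Phi(A)=(1-\lambda)A$. Put $A_i=P_iAP_i$, so that $\sum_ip_i|A_i|^2=1-\lambda$. For small $s>0$, let $f_i$ be the centered Gaussian density on $H_i$ with covariance $(I+sA_i)^{-1}$. Then
\begin{equation}\label{eq:sharp}
1-\int\prod_if_i(P_ix)^{p_i}dx=1-\frac{\prod_i\det(I+sA_i)^{p_i/2}}{\det(I+s\Phi(A))^{1/2}}=\frac{s^2}4\lambda(1-\lambda)+O(s^3).
\end{equation}
Let $\gamma_i$ be the standard Gaussian density on $H_i$, and let $\varphi_i(x)=\langle A_ix,x\rangle-\Tr A_i$. Then $\sum_ip_i\int\varphi_i^2\gamma_i=2(1-\lambda)$, and $\sqrt{f_i}=(1-\frac s4\varphi_i)\sqrt{\gamma_i}+O(s^2)$ in $L^2$.

To bound the infimum in \eqref{eq:main} from below, we only need to consider extremizers with $\|\sqrt{g_i}-\sqrt{\gamma_i}\|_{L^2}=O(s)$. Let $\nu\in\Ext$ have marginals $g_i$, and let $\tilde\nu$ be the normalized geometric mean of $\nu$ and $\gamma$. For every $i$, the measure $\tilde\nu$ is a product over $H_i\oplus H_i^\perp$. Its marginal on $H_i$ is $(1+O(s^2))\sqrt{g_i\gamma_i}$. Hence its covariance $\tilde\Sigma$ belongs to $\A$, its mean $\tilde b$ is $O(s)$, and $\int\varphi_i\,d\tilde\nu=O(s)$. Since $\Phi(A)\perp\A$,
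\[
\sum_ip_i\int\varphi_i\sqrt{g_i\gamma_i}=\big\langle\Phi(A),\tilde\Sigma-I+\tilde b\otimes\tilde b\big\rangle+O(s^3)=O(s^2).
\]
It follows that $\sum_ip_i\int(\sqrt{g_i}-\sqrt{f_i})\varphi_i\sqrt{\gamma_i}=\frac s2(1-\lambda)+O(s^2)$. By the Cauchy-Schwarz inequality,
\[
\inf_g\sum_ip_i\big\|\sqrt{f_i}-\sqrt{g_i}\big\|_{L^2}^2\ge\frac{s^2}8(1-\lambda)+O(s^3).
\]
Comparing with \eqref{eq:sharp} and letting $s\to0$ shows that the constant in \eqref{eq:main} is at most $2\lambda$.
\end{proof}

\end{document}
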